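\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Operators on $C^*$-algebras]{Operators on $C^*$-algebras preserving copies of $C[0,1]$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L05, 46B03. Secondary: 46L07, 47L20.}
\keywords{$C^*$-algebras, complemented subspaces, operator spaces, Szlenk index}

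\begin{abstract}
Rosenthal proved in 1972 that an operator on $C[0,1]$ whose adjoint has non-separable range preserves a copy of $C[0,1]$. We extend this theorem to all separable $C^*$-algebras. The copy can be found inside an abelian subalgebra, and the constant we obtain is optimal. It follows that every completely complemented subspace of a separable $C^*$-algebra either has separable dual or contains a completely complemented copy of $C[0,1]$, and that separable operator spaces with the complete separable extension property have separable duals. We also show that the Szlenk index of an operator on a separable $C^*$-algebra is determined by its abelian restrictions as soon as it is at least $\omega^\omega$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the isomorphic theory of $C(K)$-spaces rests on one principle: an operator on $C(K)$ which is large in a topological sense must be an isomorphism on a large classical subspace. In the sixties Pe{\l}czy\'nski \cite{Pel62} showed that such an operator preserves a copy of $c_0$ unless it is weakly compact. Ten years later Rosenthal \cite{Ros72} proved that, for $K$ metrizable, it preserves a copy of $C[0,1]$ unless its adjoint has separable range. In particular, $C[0,1]$ is, up to isomorphism, its only complemented subspace with non-separable dual. The ground between these two theorems is measured by the Szlenk index and was explored by Alspach \cite{Als78} and Bourgain \cite{Bou79}. Zippin's characterization of $c_0$ by the separable extension property \cite{Zip77} belongs to the same circle of ideas. We refer to \cite{Ros03a} for an account.

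A $C^*$-algebra is a noncommutative $C(K)$-space, and Rosenthal's survey \cite{Ros03b} is devoted to comparing the Banach space properties of $C^*$-algebras and their complemented subspaces with the commutative ones. The first of the two theorems above does carry over. This is a deep result of Pfitzner \cite{Pfi94}, who showed that weak compactness in the dual of a $C^*$-algebra can be tested on abelian subalgebras. The second leads to the following question (cf.\ \cite[Sec.~1]{Ros03b}), which to our knowledge has remained open.

\begin{quote}
Let $X$ be a (completely) complemented subspace of a separable $C^*$-algebra, and suppose that $X$ has non-separable dual. Must $X$ contain a (completely) isomorphic copy of $C[0,1]$? More generally, does Rosenthal's theorem hold for operators on every separable $C^*$-algebra?
\end{quote}

The answer has long been known for the identity operator, because a separable $C^*$-algebra with non-separable dual has a self-adjoint element with uncountable spectrum \cite{Woj74}. This says nothing about a general operator, which may vanish on the subalgebra so obtained. For operators on arbitrary separable Banach spaces the conclusion is false. What survives there is a theorem of Dodos \cite{Dod11}, which replaces $C[0,1]$ by a sequence resembling the basis of the James tree space.

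We answer the question in the affirmative. Let $\Delta$ be the Cantor set, and recall that $C(\Delta)$ and $C[0,1]$ are isomorphic by Milutin's theorem. For an operator $T$, let $\chi(T)$ be the measure of non-separability of its adjoint (Definition \ref{def-chi}). It is positive exactly when the adjoint has non-separable range.

\begin{theorem}[Factorization Theorem]\label{thm-main}
Let $A$ be a separable $C^*$-algebra, $Y$ a separable Banach space, $T:A\to Y$ an operator and $0<r<\chi(T)$. Then there are an abelian $C^*$-subalgebra $C\subset A$, a linear isometry $J:C(\Delta)\to C$ and an operator $Q:Y\to C(\Delta)$ such that
$$
QTJ=id_{C(\Delta)}\qquad\text{and}\qquad \n{Q}\le 1/r .
$$
\end{theorem}

No such factorization exists for $r>\chi(T)$. Since $J$ and $Q$ take values in abelian $C^*$-algebras they are automatically completely bounded, so the theorem settles the Banach space and the operator space versions of the question at once. The proof does not use Rosenthal's theorem.

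When the adjoint has separable range, its size is described by the Szlenk index $\Sz(T)$. Our second result says that this finer invariant is also seen by abelian subalgebras.

\begin{theorem}\label{thm-szlenk}
Let $T$ be an operator on a separable $C^*$-algebra $A$ and let $1\le\beta<\omega_1$. If $\Sz(T)>\omega^{1+\beta}$, then $\Sz(T|_C)>\omega^\beta$ for some abelian $C^*$-subalgebra $C\subset A$. In particular, if $\Sz(T)\ge\omega^\omega$, then $\Sz(T)$ is the supremum of $\Sz(T|_C)$ over all such $C$.
\end{theorem}

Here is the plan of the paper. Section \ref{sec-basic} fixes notation and explains what goes wrong when commutativity is dropped.

In Section \ref{sec-generic} we prove that disjoint positive functionals have mutually singular spectral measures with respect to a generic unitary. This is what brings us back to an abelian subalgebra.

Section \ref{sec-fact} contains the proof of Theorem \ref{thm-main}. In Section \ref{sec-appl} we apply it to complemented subspaces, to the complete separable extension property, and to Asplund operators on $C^*$-algebras of any density.

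Section \ref{sec-szlenk} is devoted to Theorem \ref{thm-szlenk}, and Section \ref{sec-final} collects some questions.

\section{Basic definitions}\label{sec-basic}

Scalars are complex and operators are bounded and linear. We write $E'$ for the dual of a Banach space $E$, $B_E$ for its closed unit ball and $T'$ for the adjoint of $T$. An operator \emph{preserves a copy} of $Z$ if it is bounded below on a subspace isomorphic to $Z$. The facts about operator algebras that we use are standard; our general reference is \cite{Tak79}.

\subsection{Functionals on a $C^*$-algebra}
The bidual $A''$ of a $C^*$-algebra $A$ is a von Neumann algebra, and we regard the elements of $A'$ as normal functionals on it. Every $\varphi\in A'$ can be written as
\begin{equation}\label{eq-coefficient}
\varphi=\langle\pi(\cdot)\xi,\zeta\rangle,\qquad \n{\xi}^2=\n{\zeta}^2=\n{\varphi},
\end{equation}
for a nondegenerate representation $\pi$. The Jordan decompositions of the two hermitian parts of $\varphi$ give $\varphi=\varphi_1-\varphi_2+i(\varphi_3-\varphi_4)$ with $\varphi_j\ge0$. We put
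$$
[\varphi]=\varphi_1+\varphi_2+\varphi_3+\varphi_4 ,
$$
so that $\n{\varphi}\le\n{[\varphi]}\le2\n{\varphi}$.

For a central projection $z\in A''$ let $z\varphi=\varphi(z\,\cdot)$. Then $\n{\varphi}=\n{z\varphi}+\n{(1-z)\varphi}$, and $\varphi=z\varphi$ implies $[\varphi]=z[\varphi]$. The central support of a positive functional $\rho$ is denoted by $z(\rho)$. Two positive functionals are \emph{disjoint} if their central supports are orthogonal.

If $A$ is separable, then $z(\rho)A'$ is norm separable, being the predual of a von Neumann algebra acting on the separable GNS space of $\rho$. Also, the supremum of countably many projections of the form $z(\rho)$ is again of this form.

If $A$ is unital, its unitary group $\U(A)$ is a complete metric space for the norm. By the Russo--Dye theorem, $\n{\varphi}=\sup\{\re\varphi(u):u\in\U(A)\}$. For $u\in\U(A)$, the \emph{spectral measure} $\varphi_u$ on the circle $\T$ is defined by $\int f\,d\varphi_u=\varphi(f(u))$. It is carried by the spectrum of $u$, and $|\varphi_u|\le[\varphi]_u$.

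\subsection{The measure of non-separability}

\begin{definition}\label{def-chi}
For an operator $T:E\to Y$, let $\chi(T)$ be the infimum of those $r>0$ for which there is a norm separable set $S\subset E'$ with $T'(B_{Y'})\subset S+rB_{E'}$.
\end{definition}

The members of a separable set of measures on $\Delta$ have only countably many atoms altogether, so some Dirac measure is at distance at least $1$ from that set. Thus $\chi(id_{C(\Delta)})=1$, and any factorization $QTJ=id_{C(\Delta)}$ satisfies
$$
\n{J}\n{Q}\chi(T)\ge1 .
$$
This is the sense in which Theorem \ref{thm-main} is optimal.

\subsection{Differences with the commutative setting}
In the commutative case one extracts from $T'(B_{Y'})$ uncountably many measures which are almost mutually singular, and separates them by open sets. Two difficulties appear for a general $A$.

First, the central projections which separate disjoint functionals live in $A''$. The algebra $A$ may be simple, and elements of $A$ which approximate these projections have no reason to commute.

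Second, an abelian subalgebra may fail to see a functional at all. For instance, the operator $C(\Delta,M_2)\to C(\Delta)$ which selects an off-diagonal entry vanishes on the diagonal, a maximal abelian subalgebra.

We shall look for subalgebras of the form $C^*(u)$. The first difficulty is overcome on a residual set of unitaries $u$ and the second on a non-empty open set, so one unitary takes care of both.

\section{Generic unitaries}\label{sec-generic}

In this section $A$ is a unital $C^*$-algebra. The first lemma allows us to perturb a unitary inside $A''$, where spectral projections are available, and then return to $A$.

\begin{lemma}\label{lem-approx}
Let $u\in\U(A)$ and $v\in\U(A'')$ with $\n{u-v}\le\tau<1$. Then there is a net $(u_k)$ in $\U(A)$ such that $\n{u_k-u}\le\tau$ and $f(u_k)\to f(v)$ weak$^*$ for every $f\in C(\T)$.
\end{lemma}

\begin{proof}
Write $u^*v=e^{ib}$ with $b=b^*\in A''$ and $\n{b}\le2\arcsin(\tau/2)$. By Kaplansky's density theorem there are self-adjoint $b_k\in A$ with $\n{b_k}\le\n{b}$ which converge strongly to $b$ in the universal representation. The unitaries $u_k=ue^{ib_k}$ satisfy $\n{u_k-u}\le\tau$, and $u_k\to v$, $u_k^*\to v^*$ strongly. Hence $f(u_k)\to f(v)$ strongly for trigonometric polynomials $f$, and by uniform approximation for all $f\in C(\T)$.
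\end{proof}

Category arguments for the singularity of spectral measures are familiar for unitary operators on Hilbert space; see \cite{KS01}. The next statement is of the same kind, but concerns the norm topology of an arbitrary unital $C^*$-algebra.

\begin{proposition}\label{prop-generic}
Let $\rho,\sigma\in A'$ be disjoint positive functionals. Then $\rho_u$ and $\sigma_u$ are mutually singular for all $u$ in a dense $G_\delta$ subset of $\U(A)$.
\end{proposition}

\begin{proof}
Let $G_n$ be the set of those $u\in\U(A)$ for which there is $f\in C(\T)$, $0\le f\le1$, with
$$
\rho(1-f(u))+\sigma(f(u))<1/n .
$$
This set is open. If $u\in G_n$, the measure $\rho_u\wedge\sigma_u$ has mass less than $1/n$. So it suffices to show that $G_n$ is dense.

Fix $u\in\U(A)$ and $0<\tau<1$. Choose disjoint finite sets $\Lambda_0,\Lambda_1\subset\T$ and Borel maps $g_j:\T\to\Lambda_j$ with $|g_j(\lambda)-\lambda|\le\tau$ for all $\lambda$. As $z=z(\rho)$ is central,
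$$
v=z\,g_1(u)+(1-z)\,g_0(u)
$$
is a unitary in $A''$ with $\n{u-v}\le\tau$. Take a continuous $f:\T\to[0,1]$ equal to $1$ on $\Lambda_1$ and to $0$ on $\Lambda_0$. Then $f(v)=z$, so $\rho(1-f(v))+\sigma(f(v))=0$. By Lemma \ref{lem-approx}, some element of $G_n$ lies within $\tau$ of $u$.
\end{proof}

\begin{remark}
Orthogonality of the supports would not be enough. The vector states on $M_2$ given by the two coordinate vectors have equivalent spectral measures with respect to every non-diagonal unitary.
\end{remark}

\section{The factorization theorem}\label{sec-fact}

\subsection{The disjointification lemma}
As in the commutative proof \cite{Ros72}, the first step is to produce many almost disjoint functionals.

\begin{lemma}\label{lem-disjoint}
Let $A$ be a separable $C^*$-algebra, $T:A\to Y$ an operator, $0<r<\chi(T)$ and $\eta>0$. There are an uncountable set $I$, pairwise orthogonal central projections $z_i\in A''$, and functionals $y_i'\in B_{Y'}$, $\sigma_i\in z_iA'$ $(i\in I)$ such that
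$$
r<\n{\sigma_i}\le\n{T}\qquad\text{and}\qquad\n{T'y_i'-\sigma_i}<\eta .
$$
\end{lemma}

\begin{proof}
Let $K=T'(B_{Y'})$. We choose $\varphi_\xi\in K$ for $\xi<\omega_1$ by recursion. Given the previous ones, put $w_\xi=\sup_{\zeta<\xi}z([\varphi_\zeta])$, with $w_0=0$. Since $w_\xi A'$ is separable and $r<\chi(T)$, there is $\varphi_\xi\in K$ such that $\psi_\xi=(1-w_\xi)\varphi_\xi$ has norm greater than $r$. Note that $\psi_\xi\in(w_{\xi+1}-w_\xi)A'$.

If $\xi$ is a limit ordinal, then $\n{(w_\xi-w_\zeta)\varphi_\xi}\le[\varphi_\xi](w_\xi-w_\zeta)$ tends to $0$ as $\zeta\uparrow\xi$. So there is $g(\xi)<\xi$ with $\n{(w_\xi-w_{g(\xi)})\varphi_\xi}<\eta/2$. By Fodor's pressing down lemma, $g$ takes a constant value $\zeta$ on an uncountable set $\Gamma$. Since $w_\zeta A'$ is separable, we may shrink $\Gamma$, keeping it uncountable, so that $\{w_\zeta\varphi_\xi:\xi\in\Gamma\}$ has diameter less than $\eta$. Then
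$$
\n{w_\xi\varphi_\xi-w_\nu\varphi_\nu}<2\eta\qquad(\xi,\nu\in\Gamma).
$$

Let $I$ be an uncountable collection of pairwise disjoint pairs $i=\{\xi<\nu\}$ from $\Gamma$. As $K$ is absolutely convex, $(\varphi_\xi-\varphi_\nu)/2=T'y_i'$ for some $y'_i\in B_{Y'}$. Put
$$
\sigma_i=(\psi_\xi-\psi_\nu)/2,\qquad z_i=(w_{\xi+1}-w_\xi)+(w_{\nu+1}-w_\nu).
$$
Then $\n{\sigma_i}=(\n{\psi_\xi}+\n{\psi_\nu})/2$ and $T'y_i'-\sigma_i=(w_\xi\varphi_\xi-w_\nu\varphi_\nu)/2$, which gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
Adjoin a new unit to $A$ to obtain $\widetilde A=A\oplus\mathbb C1$, and extend $T$ by $T1=0$. This does not decrease $\chi(T)$. Fix $\eta>0$ with $r+5\eta<\chi(T)$, and apply Lemma \ref{lem-disjoint} on $\widetilde A$ with $r+5\eta$ in place of $r$. The functionals $p_i=[\sigma_i]$ are non-zero and pairwise disjoint.

\medskip
\emph{Step 1: choice of the unitary.} For each $i$ there are a unitary $u_0$ from a fixed countable dense subset of $\U(\widetilde A)$ and an integer $n$ with $\re\sigma_i(u_0)>r+5\eta+1/n$. Uncountably many $i$ share the same $u_0$ and $n$, and we discard the others. As the $\sigma_i$ are uniformly bounded, there is a non-empty open set $O\subset\U(\widetilde A)$ such that
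\begin{equation}\label{eq-norming}
\re\sigma_i(u)>r+5\eta\qquad(i\in I,\ u\in O).
\end{equation}

The map $i\mapsto(y_i',p_i)$ is an injection of $I$ into $B_{Y'}\times2\n{T}B_{\widetilde A'}$. With the weak$^*$ topologies this product is compact and metrizable. We fix a compatible metric of diameter at most $1$ and transport it to $I$. Being an uncountable separable metric space, $I$ has a non-empty countable subset $D$ without isolated points.

By Proposition \ref{prop-generic} and Baire's theorem, there is $u\in O$ such that the measures $\mu_i=(p_i)_u$, $i\in D$, are pairwise singular. Let $S$ be the spectrum of $u$, and let $\lambda_0\in S$ be the image of $u$ in $\widetilde A/A=\mathbb C$. Then
$$
C=\{g(u):g\in C(S),\ g(\lambda_0)=0\}
$$
is an abelian $C^*$-subalgebra of $A$.

\medskip
\emph{Step 2: a Cantor scheme.} This step follows the usual construction of a perfect family of orthogonal measures; compare \cite{Ros72,BM81}. For every finite binary word $s$ we choose a non-empty relatively open set $W_s\subset D$ and an open set $U_s\subset S$ such that
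\begin{enumerate}[(a)]
\item $W_{s0}\cup W_{s1}\subset W_s$ and $\diam W_s\le2^{-|s|}$;
\item $\overline{U_{s0}}$ and $\overline{U_{s1}}$ are disjoint subsets of $U_s$;
\item $\mu_i(S\setminus U_s)<\eta$ for all $i\in W_s$.
\end{enumerate}
Start with $W_\emptyset=D$ and $U_\emptyset=S$. Given $W_s$ and $U_s$, take distinct $i_0,i_1\in W_s$. Their measures are mutually singular, so by regularity there are disjoint compact sets $K_0,K_1\subset U_s$ with $\mu_{i_j}(S\setminus K_j)<\eta$. Enlarge them to open sets $U_{s0},U_{s1}$ satisfying (b). The mass of a closed set is a weak$^*$ upper semicontinuous function of a positive measure. Hence (a) and (c) hold if $W_{sj}$ is a small enough neighborhood of $i_j$.

Since $\mu_i(S)\ge\n{\sigma_i}>\eta$, no $U_s$ is empty. One of $\overline{U_0}$, $\overline{U_1}$ misses $\lambda_0$. Keeping only that half of the scheme and relabeling, we may assume that $\lambda_0\notin\overline{U_\emptyset}$.

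For $t\in\Delta=\{0,1\}^{\mathbb N}$ put $F_t=\bigcap_n\overline{U_{t|n}}$. These compact sets are non-empty and pairwise disjoint. Their union $F=\bigcap_n\bigcup_{|s|=n}\overline{U_s}$ is compact, and the map $F\to\Delta$ sending $F_t$ to $t$ is continuous. By Borsuk's linear extension theorem, applied to $F\cup\{\lambda_0\}$, there is a linear isometry $E:C(\Delta)\to C(S)$ with
$$
Ef=f(t)\ \text{ on }F_t,\qquad Ef(\lambda_0)=0 .
$$
We define the isometry $J:C(\Delta)\to C$ by $Jf=u\cdot(Ef)(u)$.

\medskip
\emph{Step 3: the left inverse.} Pick $i(s)\in W_s$ for each $s$. By (a), the weak$^*$ limit $y_t'=\lim_ny'_{i(t|n)}$ exists and depends continuously on $t\in\Delta$. The function $m(t)=y_t'(Tu)$ is continuous, and $|m(t)|\ge r+4\eta$ by \eqref{eq-norming}.

Fix $f\in C(\Delta)$ and $t\in\Delta$, and let $g=Ef-f(t)$. Then $\n{g}\le2\n{f}$ and $g$ vanishes on $F_t$. For $i=i(t|n)$, condition (c) gives
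$$
\big|y_i'\big(T(u\,g(u))\big)\big|\le\eta\n{g}+\int|g|\,d\mu_i\le2\eta\n{g}+2\n{T}\sup_{U_{t|n}}|g| .
$$
The last supremum tends to $0$ by compactness. Since $u\,g(u)=Jf-f(t)u$, we obtain
$$
|y_t'(TJf)-m(t)f(t)|\le4\eta\n{f}.
$$
Define $Q_0:Y\to C(\Delta)$ by $(Q_0y)(t)=y_t'(y)/m(t)$. We have shown that
$$
\n{Q_0}\le\frac1{r+4\eta},\qquad\n{Q_0TJ-id}\le\frac{4\eta}{r+4\eta}.
$$
Thus $Q_0TJ$ has an inverse of norm at most $(r+4\eta)/r$, and $Q=(Q_0TJ)^{-1}Q_0$ has the required properties. \qed

\section{Complemented subspaces and Asplund operators}\label{sec-appl}

Recall that a bounded map from an operator space into an abelian $C^*$-algebra is completely bounded with the same norm \cite{ER00}. In particular $C(\Delta)$ and $C[0,1]$ are completely isomorphic. The following corollary answers the question from the Introduction, for quotients as well as for complemented subspaces.

\begin{corollary}\label{cor-complemented}
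Let $A$ be a separable $C^*$-algebra and let $T:A\to X$ be an operator onto a Banach space with non-separable dual, for instance a projection.
\begin{enumerate}[(a)]
\item $X$ has a complemented subspace isomorphic to $C[0,1]$.
\item If $X$ is an operator space and $T$ is completely bounded, then $X$ has a completely complemented subspace which is completely isomorphic to $C[0,1]$.
\end{enumerate}
\end{corollary}

\begin{proof}
The adjoint $T'$ is bounded below, so $\chi(T)>0$. With $J$ and $Q$ as in Theorem \ref{thm-main}, $TJ$ is an isomorphic embedding with left inverse $Q$, and $TJQ$ is a projection onto its range. In case (b) the three maps $J$, $T$ and $Q$ are completely bounded.
\end{proof}

An operator space $X$ has the \emph{complete separable extension property} (CSEP) if every completely bounded map into $X$ from a subspace of a separable operator space $Z$ has a completely bounded extension to $Z$. Rosenthal \cite{Ros00} asked whether a separable space with the CSEP must embed completely isomorphically into the $c_0$-sum of copies of the row and column Hilbert spaces; see also \cite{OR01}. This would be the operator space form of Zippin's theorem, and it would force the dual to be separable. We can now prove this last assertion.

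\begin{corollary}\label{cor-csep}
Every separable operator space with the CSEP has separable dual.
\end{corollary}

\begin{proof}
Such a space $X$ sits in a separable $C^*$-algebra $A$, and its identity extends to a completely bounded projection $A\to X$. If $X'$ is not separable, Corollary \ref{cor-complemented} gives completely bounded maps $V:C[0,1]\to X$ and $Q:X\to C[0,1]$ with $QV=id$.

Let $Z_0\subset Z$ be separable Banach spaces, with their minimal operator space structures, and let $R:Z_0\to C[0,1]$ be an operator. Then $VR$ is completely bounded, so it extends to $Z$. Composing with $Q$ we get an extension of $R$. Thus $C[0,1]$ has the separable extension property, which is false \cite{Zip77}.
\end{proof}

An operator $T:E\to Y$ is \emph{Asplund} if $(T|_Z)'$ has separable range for every separable subspace $Z\subset E$; see \cite{Bro12} for background. Our next result is the analogue of Pfitzner's theorem for this ideal. It needs no separability assumption.

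\begin{corollary}
For an operator $T$ on a $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}[(a)]
\item $T$ is Asplund.
\item The restriction of $T$ to every abelian $C^*$-subalgebra is Asplund.
\item $T$ preserves no copy of $\ell_1$.
\item $T$ preserves no copy of $C[0,1]$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (a) implies (b). It also implies (c), because $\ell_1$ has non-separable dual, and (c) implies (d), because $\ell_1$ embeds into $C[0,1]$. If (a) fails, then $\chi(T|_B)>0$ for some separable $C^*$-subalgebra $B$. Theorem \ref{thm-main}, with $Y=\overline{T(B)}$, shows that both (b) and (d) fail.
\end{proof}

\section{The Szlenk index}\label{sec-szlenk}

Throughout this section $A$ is separable. For $L\subset B_{A'}$ and $\eps>0$, let $s_\eps(L)$ be the set of $\varphi\in L$ such that $L\cap V$ has norm diameter greater than $\eps$ for every weak$^*$ neighborhood $V$ of $\varphi$. This derivation, like those below, is iterated transfinitely by taking intersections at limit ordinals. For an operator $T:A\to Y$ with $\n{T}\le1$, one has $\Sz(T)>\alpha$ precisely when $s_\eps^\alpha(T'(B_{Y'}))\ne\emptyset$ for some $\eps>0$. The index does not change when $T$ is rescaled. It is a countable ordinal of the form $\omega^\beta$ if $T$ is Asplund, and it is $\infty$ otherwise \cite{Bro12}.

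\subsection{A derivation adapted to $C^*$-algebras}
Call a sequence of contractions $a_n\in A''$ \emph{null} if $a_n^*a_n+a_na_n^*\to0$ weak$^*$. A null sequence tends to $0$ weak$^*$, and for positive contractions the converse holds. Multiplication on either side by a fixed contraction preserves null sequences.

\begin{definition}
A \emph{family} on $A$ is a weak$^*$ continuous map $t\mapsto\varphi_t$ from a compact metric space $\Omega$ into $B_{A'}$. For a $C^*$-subalgebra $B\subset A$ and $W\subset\Omega$ let
$$
\theta_B(W)=\sup\Big\{\limsup_n|\varphi_{t_n}(a_n)|:t_n\in W,\ (a_n)\text{ null in }B''\Big\},
$$
with $\theta_B(\emptyset)=0$. For $L\subset\Omega$ let
$$
d_{B,\eps}(L)=\{t\in L:\theta_B(L\cap V)>\eps\text{ for every neighborhood }V\text{ of }t\}.
$$
We omit $B$ when it is the whole algebra. A weak$^*$ compact set $K\subset B_{A'}$ is regarded as a family indexed by itself.
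\end{definition}

This is a variant of Szlenk's original derivation \cite{Szl68}, the one used in \cite{Als78,Bou79}, with null sequences in the role of weakly null ones. The set $d_{B,\eps}(L)$ is closed in $L$ and increases with $L$ and $B$. Moreover, $d^\alpha_{B,\eps}(L\cap V)=d^\alpha_{B,\eps}(L)\cap V$ for open $V$.

\begin{lemma}\label{lem-rules}
\begin{enumerate}[(a)]
\item Let $L\subset\Omega$ and $0\le c<\eps$. Suppose that $\theta_B(W)\ge\theta(W)-c$ whenever $W=d^\xi_\eps(L)\cap V$, with $\xi<\gamma$ and $V$ in a fixed base of $\Omega$. Then $d^\gamma_\eps(L)\subset d^\gamma_{B,\eps-c}(L)$.
\item Whether $d^\alpha_{B,\eps}(\Omega)$ is empty depends only on the set $\{\varphi_t|_B:t\in\Omega\}\subset B'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate by induction. For (b), let $\Psi(t)=\varphi_t|_B$. We claim that $\Psi(d_{B,\eps}(L))=d_\eps(\Psi(L))$ for compact $L$. The inclusion $\subset$ follows from continuity. Conversely, suppose that the fiber in $L$ over $\psi\in\Psi(L)$ misses $d_{B,\eps}(L)$. It is then covered by finitely many open sets $V_j$ with $\theta_B(L\cap V_j)\le\eps$, and these also cover $L\cap\Psi^{-1}(V)$ for some neighborhood $V$ of $\psi$. The value of $\theta_B$ on a finite union is the largest of its values on the pieces, so $\psi\notin d_\eps(\Psi(L))$. This proves the claim, which passes to all iterates by compactness.
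\end{proof}

\begin{lemma}\label{lem-compare}
For $L\subset B_{A'}$ we have $s^\omega_{10\eps}(L)\subset d_\eps(L)\subset s_\eps(L)$.
\end{lemma}

\begin{proof}
The second inclusion holds because $\theta(W)\le\diam W$. For the first, it suffices to show that $\theta(W)\le\eps$ implies $s^n_{10\eps}(W)=\emptyset$ for some finite $n$.

There is a positive functional $\rho$ such that $|\varphi(a)|\le2\eps$ whenever $\varphi\in W$, $a\in B_A$ and $\rho(a^*a+aa^*)\le1$. Otherwise we could choose $\varphi_n\in W$ and $a_n\in B_A$ with $|\varphi_n(a_n)|>2\eps$ and $\sum_{k<n}[\varphi_k](a_n^*a_n+a_na_n^*)\le1/n$. Let $q$ be the support of $\rho_0=\sum_k2^{-k}[\varphi_k]$. Since $\rho_0$ is faithful on $qA''q$ and $\rho_0(a_n^*a_n+a_na_n^*)\to0$, the sequence $(qa_nq)$ is null. But $\varphi_n(qa_nq)=\varphi_n(a_n)$, which contradicts $\theta(W)\le\eps$.

Let $R$ be an operator from $A$ into a Hilbert space with $\n{Ra}=2\eps\rho(a^*a+aa^*)^{1/2}$. By homogeneity, $|\varphi(a)|\le2\eps\n{a}+\n{Ra}$ for $\varphi\in W$. By the Hahn--Banach theorem the function
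$$
g(\varphi)=\min\{\n{\xi}:\n{\varphi-R'\xi}\le2\eps\}
$$
is at most $1$ on $W$. Suppose that $g\le c$ on $W_0\subset W$, and let $\varphi\in s_{10\eps}(W_0)$. There are $\varphi_n\in W_0$ tending weak$^*$ to $\varphi$ with $\n{\varphi_n-\varphi}>5\eps$. We may assume that the minimizers $\xi_n$ for $\varphi_n$ converge weakly to some $\xi$. Then $\n{\varphi-R'\xi}\le2\eps$ and $\n{R}\n{\xi_n-\xi}>\eps$, so
$$
g(\varphi)^2\le\n{\xi}^2\le c^2-\eps^2/\n{R}^2 .
$$
Hence finitely many derivations exhaust $W$.
\end{proof}

\subsection{Passing to an abelian subalgebra}
The next lemma takes the place of Proposition \ref{prop-generic}. No central projection is available now, and we use instead projections which commute with a finite spectral partition of $u$.

\begin{lemma}\label{lem-transfer}
Let $A$ be unital, $u_0\in\U(A)$ and $0<\delta<1$. Let $W_1,W_2,\dots$ be subsets of $\{t\in\Omega:\re\varphi_t(u_0)>\n{\varphi_t}-\delta\}$. Then there is $u\in\U(A)$ such that
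$$
\theta_{C^*(u)}(W_j)\ge\theta(W_j)-7\sqrt\delta\qquad\text{for all }j.
$$
\end{lemma}

\begin{proof}
We may assume that no $W_j$ is empty. Write $\theta_j=\theta(W_j)$. Choose functionals $\varphi_{j,n}\in\{\varphi_t:t\in W_j\}$ and null sequences $(a_{j,n})_n$ with $|\varphi_{j,n}(a_{j,n})|>\theta_j-\sqrt\delta$, and let $\rho=\sum_{j,n}2^{-j-n}[\varphi_{j,n}]$.

Let $O$ be the open ball of radius $\delta$ around $u_0$ in $\U(A)$. Let $G_{j,m}$ be the open set of those $u\in O$ for which there are $n$ and a continuous $f:\T\to[0,1]$ with
\begin{equation}\label{eq-G}
\rho(f(u))<1/m,\qquad|\varphi_{j,n}(uf(u))|>\theta_j-7\sqrt\delta .
\end{equation}
Suppose that $u$ belongs to every $G_{j,m}$. Fix $j$, and let $f_m$ witness $u\in G_{j,m}$. If $q$ is the support of $\rho_u$ in $C^*(u)''$, the sequence $(q\,uf_m(u))_m$ is null. Multiplication by $q$ does not affect the values of the $\varphi_{j,n}$ on $C^*(u)''$, since $(\varphi_{j,n})_u\ll\rho_u$. Hence $\theta_{C^*(u)}(W_j)\ge\theta_j-7\sqrt\delta$. By Baire's theorem, it remains to see that $G_{j,m}$ is dense in $O$.

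We drop the index $j$. Fix $u\in O$ and $0<\tau<\delta-\n{u-u_0}$. Write $\varphi_n(u\,\cdot)$ as in \eqref{eq-coefficient}. Then $\n{\xi-\zeta}^2=2\n{\varphi_n}-2\re\varphi_n(u)<4\delta$. So the positive functional $\psi_n=\langle\pi(\cdot)\xi,\xi\rangle$ satisfies
$$
\n{\psi_n}\le1,\qquad\n{\varphi_n(u\,\cdot)-\psi_n}\le2\sqrt\delta .
$$
Put $x_n=u^*a_n$ and $b_n=(|x_n|+|x_n^*|)/2$. Then $(b_n)$ is null, and by the Cauchy--Schwarz inequality
$$
\psi_n(b_n)\ge\psi_n(|x_n|)^{1/2}\psi_n(|x_n^*|)^{1/2}\ge|\psi_n(x_n)|>\theta-3\sqrt\delta .
$$

Divide $\T$ into $l$ half-open arcs of length less than $\tau$, and let $P_1,\dots,P_l\in A''$ be the corresponding spectral projections of $u$. The elements $c_n=\sum_kP_kb_nP_k$ form a null sequence and satisfy $b_n\le lc_n$. Let $\kappa=\delta/(9l)$ and $e_n=1_{[\kappa,1]}(c_n)$. The projections $e_n$ commute with every $P_k$. They form a null sequence, since $e_n\le c_n/\kappa$. Also $(1-e_n)b_n(1-e_n)\le\delta/9$, whence
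$$
\psi_n(b_n)^{1/2}\le\psi_n(e_n)^{1/2}+\sqrt\delta/3 .
$$
Therefore $\psi_n(e_n)>\theta-4\sqrt\delta$, and $|\varphi_n(ue_n)|>\theta-6\sqrt\delta$.

Fix $n$ with $\rho(e_n)<1/m$. Choose distinct points $\lambda_k,\nu_k$ in the $k$-th arc, and put
$$
v=\sum_{k=1}^l\big(\lambda_ke_n+\nu_k(1-e_n)\big)P_k .
$$
This is a unitary with $\n{u-v}\le\tau<\sqrt\delta$. If a continuous $f:\T\to[0,1]$ equals $1$ at every $\lambda_k$ and $0$ at every $\nu_k$, then $f(v)=e_n$. So $v$ satisfies \eqref{eq-G}. By Lemma \ref{lem-approx}, so does a unitary of $A$ within $\tau$ of $u$.
\end{proof}

\begin{proposition}\label{prop-transfer}
For every $\delta>0$ there is an integer $N=N(\delta)$ with the following property. If a family on a separable $C^*$-algebra $A$ satisfies $d_\eps^{\gamma\cdot N}(\Omega)\ne\emptyset$, where $\eps>\delta$ and $\gamma$ is countable, then $d^\gamma_{C,\eps-\delta}(\Omega)\ne\emptyset$ for some abelian $C^*$-subalgebra $C\subset A$.
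\end{proposition}

\begin{proof}
Suppose first that $A$ is unital, and take $N>2$ with $7\sqrt{2/N}\le\delta$. The numbers $M_j=\sup\{\n{\varphi_t}:t\in d_\eps^{\gamma\cdot j}(\Omega)\}$, $0\le j\le N$, decrease and lie in $[0,1]$. So $M_{j+1}\ge M_j-1/N$ for some $j<N$. Choose $t_0\in d_\eps^{\gamma\cdot(j+1)}(\Omega)$ and $u_0\in\U(A)$ with $\re\varphi_{t_0}(u_0)>M_j-2/N$. The set
$$
L=\{t\in d_\eps^{\gamma\cdot j}(\Omega):\re\varphi_t(u_0)>M_j-2/N\}
$$
is relatively open in $d_\eps^{\gamma\cdot j}(\Omega)$, so $t_0\in d_\eps^\gamma(L)$. Apply Lemma \ref{lem-transfer}, with $2/N$ in place of $\delta$, to the sets $d_\eps^\xi(L)\cap V$, where $\xi<\gamma$ and $V$ runs over a countable base. Lemma \ref{lem-rules}(a) gives the result with $C=C^*(u)$.

In general, extend each $\varphi_t$ to $\widetilde A$ by $\varphi_t(1)=0$, and apply the unital case to the family $\varphi_t/2$, with $\eps/2$ and $\delta/2$. Then take $C=C^*(u)\cap A$. Adjoining a unit adds a one-dimensional summand to the bidual, on which null sequences tend to $0$ in norm. Hence $\theta_{\widetilde A}=\theta_A$ and $\theta_{C^*(u)}=\theta_C$.
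\end{proof}

\subsection{The localization lemma}
The subalgebra in Proposition \ref{prop-transfer} depends on $\gamma$. To combine infinitely many of them, we place them in mutually orthogonal parts of $A$.

\begin{lemma}\label{lem-local}
Let $K\subset B_{A'}$ be weak$^*$ compact and let $\alpha=\omega^\beta$ with $1\le\beta<\omega_1$. Suppose that $d_\eps^\alpha(K)\ne\emptyset$ and $0<16\sqrt\delta<\eps$. Given ordinals $\gamma_1,\gamma_2,\ldots<\alpha$, there are pairwise orthogonal $C^*$-subalgebras $B_k\subset A$ with $d^{\gamma_k}_{B_k,\eps-16\sqrt\delta}(K)\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the compact metrizable space of pairs $t=(\varphi_t,p_t)$ such that $\varphi_t\in K$, $p_t\in A'$ is positive with $\n{p_t}\le2$, and
\begin{equation}\label{eq-dominate}
|\varphi_t(a)|^2\le\min\{p_t(a^*a),p_t(aa^*)\}\qquad(a\in A).
\end{equation}
By Kaplansky's theorem, \eqref{eq-dominate} persists for $a\in A''$. By \eqref{eq-coefficient}, every element of $K$ occurs as some $\varphi_t$. So Lemma \ref{lem-rules}(b) allows us to work with $\Omega$ instead of $K$.

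Fix $o\in d_\eps^\alpha(\Omega)$, a decreasing base $(V_n)$ of open neighborhoods of $o$, and ordinals $\alpha_n<\alpha$ increasing to $\alpha$. Let $(g_j)$ be dense in the unit ball of $A+\mathbb C1\subset A''$, and put $\rho=\sum_j2^{-j}p_o(g_j^*\cdot g_j)$. The numbers
$$
m_n=\sup\{p_t(x):t\in d_\eps^{\alpha_n}(\Omega)\cap V_n,\ x\in A'',\ 0\le x\le1,\ \rho(x)<1/n\}
$$
decrease to a limit $m$. By Kaplansky's theorem, they do not change if we require $x\in A$. Fix $N$ with $m_N<m+\delta$. Choose $t_n\in d_\eps^{\alpha_n}(\Omega)\cap V_n$ and positive contractions $x_n\in A$ with $\rho(x_n)<1/n$ and $p_{t_n}(x_n)>m-\delta$. Note that $t_n\to o$, and that $x_n\to0$ strongly in the GNS representation of $p_o$. For $n\ge N$ let
$$
L_n=\{t\in d_\eps^{\alpha_N}(\Omega)\cap V_N:p_t(x_n)>m-\delta\}.
$$
If $\gamma<\alpha$, then $\alpha_N+\gamma<\alpha$, so $t_n\in d_\eps^\gamma(L_n)$ for all large $n$.

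For non-empty $L\subset\Omega$, define a seminorm on $A''$ by
$$
|c|_L=\sup\Big\{\limsup_jp_{s_j}(c^*b_jc)^{1/2}:s_j\in L,\ (b_j)\text{ positive and null}\Big\}.
$$
It satisfies $|gc|_L\le\n{g}\,|c|_L$ and $|c|_L^2\le\sup_{t\in L}p_t(c^*c)$. We claim that
\begin{equation}\label{eq-small}
|1-x_n|_{L_n}\le\sqrt{2\delta}.
\end{equation}
Indeed, let $h=(1-x_n)^{1/2}$ and let $(b_j)$ be positive and null. Then $x_n+hb_jh$ is a positive contraction, on which $\rho$ is less than $1/N$ for large $j$. For such $j$ and $t\in L_n$ we get $p_t(hb_jh)\le m_N-p_t(x_n)<2\delta$. Hence $|h|_{L_n}\le\sqrt{2\delta}$, and \eqref{eq-small} follows.

We now construct the $B_k$ inductively. Suppose that we have $B_1,\dots,B_{k-1}$ and a positive contraction $c\in1+A$ with
\begin{equation}\label{eq-induction}
cB_j=0\quad(j<k),\qquad p_o((1-c)^2)<\delta .
\end{equation}
At the start we take $c=1$. For large $n$ put
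$$
y=cx_nc,\qquad q=1_{(1/2,1]}(y),\qquad L=\{t\in L_n:p_t((1-c)^2)<\delta\}.
$$
Let $B_k$ be the hereditary subalgebra generated by $(y-\frac12)_+$, so that $B_k''=qA''q$. It is orthogonal to $B_j$ for $j<k$, because $yB_j=0$.

The positive contraction $\widehat c=(1-2y)_+\,c\,(1-2y)_+$ lies in $1+A$ and annihilates $B_1,\dots,B_k$. As $n\to\infty$, it tends strongly to $c$ in the GNS representation of $p_o$. We can therefore fix $n$ so large that $p_o((1-\widehat c)^2)<\delta$ and $t_n\in d_\eps^{\gamma_k}(L)$. Then \eqref{eq-induction} holds at the next stage, with $\widehat c$ in place of $c$.

It remains to estimate $\theta_{B_k}$ on $L$. From $1-y=(1-c)+c(1-x_n)+cx_n(1-c)$ and \eqref{eq-small} we get $|1-y|_L\le4\sqrt\delta$. Since $1-q=g(1-y)$ for some $g\in A''$ with $\n{g}\le2$, it follows that $|1-q|_L\le8\sqrt\delta$. If $(a_j)$ is null in $A''$, then $(qa_jq)$ is null in $B_k''$. For $s_j\in L$, we write $a_j-qa_jq=(1-q)a_j+qa_j(1-q)$ and use \eqref{eq-dominate} to obtain
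\begin{multline*}
|\varphi_{s_j}(a_j-qa_jq)|\le p_{s_j}\big((1-q)a_ja_j^*(1-q)\big)^{1/2}\\
+p_{s_j}\big((1-q)a_j^*a_j(1-q)\big)^{1/2}.
\end{multline*}
The upper limit of the right-hand side is at most $16\sqrt\delta$. Thus $\theta_{B_k}(W)\ge\theta(W)-16\sqrt\delta$ for all $W\subset L$, and Lemma \ref{lem-rules}(a) finishes the proof.
\end{proof}

For the derivation $d$ we can now pass to an abelian subalgebra with no loss in the ordinal and an arbitrarily small loss in the constant.

\begin{theorem}\label{thm-derivation}
Let $K\subset B_{A'}$ be weak$^*$ compact, $\alpha=\omega^\beta$ with $1\le\beta<\omega_1$, and $0<\eps_0<\eps$. If $d_\eps^\alpha(K)\ne\emptyset$, then $d^\alpha_{\eps_0}(K|_C)\ne\emptyset$ for some abelian $C^*$-subalgebra $C\subset A$.
\end{theorem}

\begin{proof}
Choose $\delta>0$ with $\eps-16\sqrt\delta-\delta\ge\eps_0$, and ordinals $\alpha_k<\alpha$ increasing to $\alpha$. Apply Lemma \ref{lem-local} with $\gamma_k=\alpha_k\cdot N(\delta)<\alpha$. Proposition \ref{prop-transfer}, applied in $B_k$, gives an abelian $C_k\subset B_k$ with $d^{\alpha_k}_{C_k,\eps_0}(K)\ne\emptyset$. The $C_k$ are pairwise orthogonal, so they generate an abelian $C^*$-algebra $C$. The compact sets $d^{\alpha_k}_{C,\eps_0}(K)$ are non-empty and decrease to $d^\alpha_{C,\eps_0}(K)$. The conclusion follows from Lemma \ref{lem-rules}(b).
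\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-szlenk}]
Assume that $\n{T}\le1$ and let $K=T'(B_{Y'})$. By Lemma \ref{lem-compare} and induction, $s_{10\eps}^{\omega\cdot\alpha}(K)\subset d_\eps^\alpha(K)$ for every ordinal $\alpha$. Take $\alpha=\omega^\beta$, so that $\omega\cdot\alpha=\omega^{1+\beta}$. The hypothesis gives $d_\eps^\alpha(K)\ne\emptyset$ for some $\eps>0$. By Theorem \ref{thm-derivation} and Lemma \ref{lem-compare}, there is an abelian $C$ with
$$
s^\alpha_{\eps/2}(K|_C)\supset d^\alpha_{\eps/2}(K|_C)\ne\emptyset .
$$
Since $K|_C=(T|_C)'(B_{Y'})$, this means that $\Sz(T|_C)>\omega^\beta$.

For Asplund $T$ the last assertion follows, because $\Sz(T|_C)\le\Sz(T)$, both indices are powers of $\omega$, and $1+\beta=\beta$ for infinite $\beta$. If $T$ is not Asplund, it follows from Theorem \ref{thm-main}.
\end{proof}

\begin{remark}\label{rmk-bottom}
The last assertion of Theorem \ref{thm-szlenk} does not extend to all values of the index. The operator $a\mapsto ae_1$ from the compact operators onto $\ell_2$ has Szlenk index $\omega$. Its restrictions to abelian subalgebras are compact, because these subalgebras are finite-dimensional or isomorphic to $c_0$. They therefore have index $1$.
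\end{remark}

\section{Conclusions and some open questions}\label{sec-final}

Together with Pfitzner's theorem, the results above show that abelian subalgebras decide three properties of an operator on a separable $C^*$-algebra: weak compactness, separability of the range of the adjoint, and the inequality $\Sz(T)\le\omega^\beta$ for infinite $\beta$. We finish with three questions that our arguments do not answer.

\medskip
\textbf{Problem 1:} Corollary \ref{cor-csep} is only a first step towards the embedding problem of \cite{Ros00}. A positive solution of that problem would imply that every separable operator space with the CSEP has Szlenk index at most $\omega$. Is this the case?

\medskip
\textbf{Problem 2:} Is the exponent $1+\beta$ in Theorem \ref{thm-szlenk} optimal for every finite $\beta\ge1$? Remark \ref{rmk-bottom} shows that the corresponding loss does occur at $\beta=0$.

\medskip
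\textbf{Problem 3:} Does every operator on a separable $JB^*$-triple whose adjoint has non-separable range preserve a copy of $C[0,1]$? For ternary rings of operators this follows from Theorem \ref{thm-main}, since they are complemented in their linking algebras.

\end{document}
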